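# The order of growth in the Halmos similarity problem and in Peller's inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain proved that a polynomially bounded $n\times n$ matrix is similar to a contraction with condition number $O(\log n)$. Pisier's counterexample to the Halmos problem gives the lower bound $c\sqrt{\log n}$. We show that the true order is $\log n\cdot\exp(-\Theta(\log^* n))$, where $\log^*$ is the iterated logarithm. We obtain the same order for the best constant in von Neumann's inequality for power bounded operators and polynomials of degree $n$.

## 1. Introduction

A Hilbert space operator $T$ is *$M$-power bounded* if $\|T^k\|\le M$ for all $k\ge0$. It is *$M$-polynomially bounded* if $\|f(T)\|\le M\|f\|_\infty$ for every scalar polynomial $f$, the supremum being taken on the unit circle. Halmos asked whether every polynomially bounded operator is similar to a contraction.

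This problem lies behind the Hankel forms and factorization theorems studied by Cohn and Verbitsky [3] and Rydhe [11, 12]. Scalar Foguel–Hankel operators give no counterexample [1, 2], but vector-valued ones do, as Pisier showed [10]; see also Davidson and Paulsen [4]. Rydhe's non-factorization theorem is another instance of this gap between the scalar and vector-valued theories. We determine how large the gap in the similarity problem can be. Put
$$\sigma_M(n)=\sup_T\ \inf\{\|S\|\|S^{-1}\|:\ \|S^{-1}TS\|\le1\},$$
where $T$ ranges over the $M$-polynomially bounded $n\times n$ matrices, and
$$\Pi_M(n)=\sup\{\|f(T)\|:\ T\text{ is $M$-power bounded},\ \deg f\le n,\ \|f\|_\infty\le1\}.$$

**Previous results.** The best bounds known to me, for fixed $M>1$, are
$$c_M\sqrt{\log n}\le\sigma_M(n)\le CM^4\log n,$$
due to Pisier [10] and Bourgain [2] respectively. Peller [9] proved $\Pi_M(n)\le CM^2\log n$. Examples of Vitse give $\Pi_M(n)\ge c(\log n)^\delta$ for every $\delta<1$, with $M$ depending on $\delta$; see [14] and the account in [13].

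**New results.** Let $\log^*n$ be the number of times $\log_2$ must be applied to $n$ to obtain a number at most $1$.

**Theorem A.** *For every $M>1$ there is $C_M$ such that for all $n\ge2$,*
$$e^{-C_M\log^*n}\,\log n\ \le\ \sigma_M(n)\ \le\ C_M\,e^{-\log^*n/(50M^2)}\,\log n .$$
*The lower bound is attained by nilpotent matrices.*

**Theorem B.** *The same two bounds hold for $\Pi_M(n)$. The upper bound also holds for matrix-valued polynomials of any size.*

Thus neither Bourgain's nor Peller's estimate is sharp: both quantities are $o(\log n)$. Yet for every $M>1$ both eventually exceed $\log n/\log\log\cdots\log n$, with any fixed number of logarithms. The best constant multiplying $\log^*n$ is not determined here.

Section 3 proves the upper bound in terms of the degree, by a quantitative ergodic argument for the shift of frequency scales. Section 4 passes from degree to dimension. Section 5 constructs the examples, which are shifts on spaces normed by nested matrix-weighted square functions. The use of a martingale on concentric circles, and of a derivation as a corner of the operator, comes from [10].

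Besides standard martingale inequalities, we use three published theorems. For a matrix polynomial $F$, write $F(T)=\sum\hat F(k)\otimes T^k$.

* **Paulsen [8].** The infimum in the definition of $\sigma_M$ equals $\sup\|F(T)\|$ over all analytic matrix polynomials with $\|F\|_\infty\le1$.
* **Nehari–Page [7].** For $B\in L^\infty(M_d)$, the distance from $B$ to $H^\infty(M_d)$ is attained. It equals $\sup|\langle Bg,h\rangle|$ over unit vectors $g\in H^2(\mathbb C^d)$ and $h\perp H^2(\mathbb C^d)$.
* **Carleson's corona theorem [6].** If $\|B_i\|_\infty\le 1$ and $|B_1|+|B_2|\ge1/2$ in the disc, then $B_1g_1+B_2g_2=1$ for some $g_i\in H^\infty$ with norms bounded by an absolute constant.

## 2. Preliminaries

We identify functions on the circle with $2\pi$-periodic functions. The *spectrum* of a function is the support of its Fourier coefficients.

Let $\mathcal P_\rho(t)=\rho/(\pi(\rho^2+t^2))$ and $\phi_m$ be the Cauchy and Fejér probability densities on $\mathbb R$. Their Fourier transforms are $e^{-\rho|k|}$ and $(1-|k|/m)_+$. They satisfy $\phi_m\le C\mathcal P_{1/m}$ and $\int_{|t|>u}\mathcal P_\rho\le\rho/u$.

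Put $V_mG=(2\phi_{2m}-\phi_m)*G$, so that $\|V_mG\|_\infty\le3\|G\|_\infty$. The multiplier of $V_m$ equals $1$ on $[-m,m]$, vanishes off $(-2m,2m)$, and increases with $m$.

**Lemma 1** (Peller). *Let $T$ be $M$-power bounded, and let $G$ be a matrix polynomial with spectrum in $[a,b]$, where $a\ge0$ and $b\ge1$. Then*
$$\|G(T)\|\le CM^2\log\frac{2b}{\max(a,1)}\,\|G\|_\infty .$$

*Proof.* For finitely supported sequences $\alpha,\beta$ on $\{0,1,\dots\}$,
$$\sum_k(\alpha*\beta)_k\,\hat G(k)\otimes T^k=\int_{\mathbb T}\Big(\sum_j\beta_j\bar\zeta^j I\otimes T^j\Big)(G(\zeta)\otimes I)\Big(\sum_j\alpha_j\bar\zeta^jI\otimes T^j\Big).$$
By Parseval's identity, this has norm at most $M^2\|\alpha\|_2\|\beta\|_2\|G\|_\infty$. For integers $c\ge m\ge 1$, the tent $(1-|k-c|/m)_+$ is such a convolution with $\|\alpha\|_2\|\beta\|_2=1$. On $k\geq0$, the multiplier of $V_{2m}-V_m$ is the tent at $2m$ plus half the tent at $3m$. Now sum the nonzero terms of $G=V_1G+\sum_{j\ge0}(V_{2^{j+1}}-V_{2^j})G$. ∎

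## 3. The upper bound in terms of the degree

In Sections 3 and 4, constants depend only on $M$.

Let $T$ be $M$-power bounded on $\mathcal H$. Let $F$ be an analytic $d\times d$ polynomial of degree at most $n$ with $\|F\|_\infty\le1$. Fix unit vectors $x,y\in\mathbb C^d\otimes\mathcal H$ and put $\nu(G)=\langle G(T)x,y\rangle$. We estimate $\nu(F)$.

Let $r$ be a large integer, to be chosen later, and set
$$\varepsilon=2^{-r},\qquad q=4^r,\qquad n_s=q^s,\qquad N=\lceil\log_2n\rceil .$$
Put $F_s=(V_{2n_{s+1}}-V_{2n_s})F$ for $s\ge1$, and $F_s=0$ for $s\le0$. Then $F_s$ has spectrum in $[2n_s,4n_{s+1}]$ and vanishes for $s>N$. Every sum of consecutive $F_s$ has norm at most $6$.

Consider sequences $a=(a_s)_{s=1}^N$ of matrix trigonometric polynomials with $\deg a_s\le n_s$. Products of sequences are taken termwise. Define
$$(Ua)_1=0,\qquad (Ua)_s=a_{s-1},\qquad \Lambda(a)=\frac1N\sum_s\nu(F_sa_s).$$
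Then $\Lambda(U^ja)=N^{-1}\sum_s\nu(F_{s+j}a_s)$, so Lemma 1 gives
$$|\Lambda(U^ja)|\le Cr\max_s\|F_{s+j}a_s\|_\infty. \tag{1}$$

For $0\le i\le r$, let $\mathcal T_i$ be the set of sequences with $\|a_s\|_\infty\le1$ and $\deg a_s\le i\,n_{s-1}$. It is convex and $U$-invariant. Define a Hilbert seminorm by
$$[a]^2=\frac1N\sum_s\|a_s\xi_s\|_2^2,\qquad \xi_s(\zeta)=n_s^{-1/2}\sum_{0\le j<n_s}\zeta^{-j}(I\otimes T^j)x .$$
Here $a_s$ acts on the factor $\mathbb C^d$. Note that $\|\xi_s\|_2\le M$.

**Lemma 2.** *For $a\in\mathcal T_r$ and $j\ge1$,*
$$|\Lambda(a)|\le Cr[a],\qquad [U^ja]\le2M[a]+2M\varepsilon .$$

*Proof.* Fix $s$ and put $D=rn_{s-1}\le n_s/4$. For $k\ge s$ and $D\le i<n_k-D$, the coefficient of $\zeta^{-i}$ in $a_s\xi_k$ is $n_k^{-1/2}(z^ia_s)(T)x$. Taking $k=s$, we find $i\in[D,n_s)$ with $\|(z^ia_s)(T)x\|\le\sqrt2\|a_s\xi_s\|_2$. By power boundedness,
$$\|(z^ia_s)(T)x\|\le\sqrt2M\|a_s\xi_s\|_2\qquad\text{for all } i\ge n_s. \tag{2}$$
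The first assertion follows by writing $F_sa_s=(z^{-n_s}F_s)(z^{n_s}a_s)$ and applying Lemma 1 to the first factor.

Now let $k>s$. By (2), the part of $a_s\xi_k$ with $n_s\le i<n_k-D$ has norm at most $\sqrt2M\|a_s\xi_s\|_2$. The other coefficients involve at most $n_s+3D\le2n_s$ terms of $\xi_k$. So the remaining part has norm at most $M(2n_s/n_k)^{1/2}\le\sqrt2M\varepsilon$. This gives the second assertion. ∎

The next lemma builds matrix cutoffs that cover the places where $F$ oscillates and yet form a sparse family.

**Lemma 3.** *For every integer $R\ge1$ there is $p\in\mathcal T_1$, with $0\le p_s\le I$, such that:*

(a) *$\|F_{s+j}(I-p_s)\|_\infty\le C\varepsilon$ for $0\le j\le R$;*

(b) *if $t\ge1$ and $h$ is a $\mathbb C^d$-valued trigonometric polynomial of degree at most $n_t$, then $\sum_{s\ge t}\|p_sh\|_2^2\le K\|h\|_2^2$, where $K=Cq^{2R+6}$.*

*Proof.* Put $\rho_s=q^{2-s}$ and $b_s=\mathcal P_{\rho_s}*\sum_{j=0}^RF_{s+j}^*F_{s+j}$. Let $e_s(\theta)$ be the spectral projection of $b_s(\theta)$ for the interval $(q^{-R-4},\infty)$. Define $p_s=\phi_{n_{s-1}}*e_s$.

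(a) Let $D=4n_{s+R+1}$. Since $F_{s+j}=V_DF_{s+j}$, Cauchy–Schwarz gives
$$F_{s+j}^*F_{s+j}\le C\,\mathcal P_{1/D}*(F_{s+j}^*F_{s+j}).$$
Also $\mathcal P_{1/D}(u)\le CD\rho_s\mathcal P_{\rho_s}(u')$ when $|u-u'|\le\rho_s$. Hence, for $|\theta-\theta'|\le\rho_s$,
$$F_{s+j}(\theta)^*F_{s+j}(\theta)\le Cq^{R+3}b_s(\theta'),\qquad\text{so}\qquad\|F_{s+j}(\theta)(I-e_s(\theta'))\|\le C\varepsilon .$$
The mass of $\phi_{n_{s-1}}$ outside $[-\rho_s,\rho_s]$ is at most $C/q$. This proves (a).

(b) Let $\|h\|_2=1$ and write $h_u=h(\cdot+u)$. For a symmetric probability density $\kappa$,
$$\int\kappa(u)\|h_u-h\|_2^2\,du=2\sum_k(1-\hat\kappa(k))|\hat h(k)|^2. \tag{3}$$
Applying (3) to $\phi_m$ and $\phi_{2m}$ gives $\|V_m(Fh)-(V_mF)h\|_2^2\le Cn_t/m$. The multipliers of $V_{2n_{k+1}}-V_{2n_k}$ are nonnegative and have sum at most $1$. Therefore
$$\sum_{k\ge t}\|F_kh\|_2^2\le2\|Fh\|_2^2+C\sum_{k\ge t}q^{t-k}\le C .$$
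Put $\kappa_s=\phi_{n_{s-1}}*\mathcal P_{\rho_s}$. Using $p_s^2\le p_s$, $e_s\le q^{R+4}b_s$ and (3), we get
$$\|p_sh\|_2^2\le q^{R+4}\sum_{j=0}^R\int\kappa_s(u)\|F_{s+j}h_u\|_2^2\,du\le Cq^{R+4}\sum_{j=0}^R\big(\|F_{s+j}h\|_2^2+q^{t-s+2}\big).$$
Sum over $s\ge t$. ∎

Given $R$, take $p$ and $K\ge R$ as in Lemma 3, and set
$$\ell_1=\lceil K/\varepsilon^2\rceil,\quad \ell=\ell_1^2,\quad R'=\lceil e^{\ell/\varepsilon}\rceil,\quad \Sigma=\sum_{j=1}^{R'}\frac1j,\quad \mathcal A=\frac1\Sigma\sum_{j=1}^{R'}\frac{U^j}j .$$
Then $\Sigma\ge\ell/\varepsilon$. The coefficient sequences of $\mathcal AU^j$ and $\mathcal A$ differ by at most $2j/\Sigma$ in $\ell^1$ norm. So (1) gives
$$|\Lambda(U^j\mathcal Aa)-\Lambda(\mathcal Aa)|\le Cr\varepsilon\qquad(a\in\mathcal T_r,\ 0\le j\le\ell). \tag{4}$$

The key point is that $\Lambda\circ\mathcal A$ almost vanishes on the sparse family.

**Lemma 4.** *For $a\in\mathcal T_{r-1}$ we have $|\Lambda(\mathcal A(pa))|\le Cr^2\varepsilon$.*

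*Proof.* By (4) we may replace $pa$ by $B=\ell^{-1}\sum_{j=1}^\ell U^j(pa)$. Thus $B_1=0$, and for $s\geq2$,
$$B_s=\frac1\ell\sum_{t=t_0}^{s-1}p_ta_t,\qquad t_0=\max(1,s-\ell).$$

We first approximate $B_s$ by an analytic polynomial. Let $g\in H^2(\mathbb C^d)$ and $h\in L^2(\mathbb C^d)$ be unit vectors, with the spectrum of $h$ in $(-\infty,n_{t_0})$. Let $h^t$ be the Fourier truncation of $h$ to $[-n_t,n_t]$. For $t\ge t_0$,
$$|\langle p_ta_tg,h\rangle|=|\langle p_ta_tg,h^t\rangle|\le\|p_th^t\|_2 .$$
Split $[t_0,s-1]$ into at most $\ell_1$ runs of at most $\ell_1$ consecutive integers. On a run $[t',t'']$, Lemma 3(b) gives
$$\sum_{t=t'}^{t''}\|p_th^t\|_2^2\le2K+2\ell_1\|h^{t''}-h^{t'}\|_2^2 .$$
The differences $h^{t''}-h^{t'}$ are orthogonal, so the sum over all runs is at most $4K\ell_1$. Hence
$$|\langle B_sg,h\rangle|\le(4K\ell_1/\ell)^{1/2}\le2\varepsilon .$$
By Nehari–Page, $B_s$ is within $2\varepsilon$ of an element of $z^{n_{t_0}}H^\infty(M_d)$. Apply $V_{n_{s-1}}$, which fixes $B_s$. We obtain a polynomial $G_s$ with spectrum in $[n_{t_0},2n_{s-1}]$ and $\|B_s-G_s\|_\infty\le6\varepsilon$. Put $G_1=0$. By (1), it suffices to estimate $\Lambda(\mathcal AG)$.

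We have the identity
$$N\Sigma\,\Lambda(\mathcal AG)=\sum_{0<|k-s|\le R'}\frac{\langle G_s(T)x,F_k(T)^*y\rangle}{k-s}+\sum_s\nu\Big(\Big(\sum_{j=1}^{R'}\frac{F_{s-j}}j\Big)G_s\Big).$$
By Lemma 1, $\|G_s(T)\|\le Cr\ell$ and $\|F_k(T)\|\le Cr$. The truncated Hilbert matrices are uniformly bounded, because the partial sums of $\sum\sin(j\theta)/j$ are. So the first sum is at most $CNr^2\ell$ in modulus.

Summation by parts gives $\|\sum_jF_{s-j}/j\|_\infty\le6$. The product of this polynomial with $G_s$ has spectrum in $[n_{t_0},6n_s]$. By Lemma 1, the second sum is at most $CNr\ell$ in modulus. Since $\Sigma\ge\ell/\varepsilon$, the lemma follows. ∎

**Proof of the upper bound in Theorem B.** Put $R_0=r$ and $R_{i+1}=R_i'$. Let
$$\vartheta=\frac1{1+4M^2},\qquad\gamma^2=(1-\vartheta)^2+4M^2\vartheta^2=\frac{4M^2}{1+4M^2}.$$
We claim that for $0\le i\le r$ there is a convex combination $\Omega_i$ of $U^0,\dots,U^{R_i}$ such that
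$$|\Lambda(\Omega_ia)|\le C'r\gamma^i[a]+C''\,i\,r^2\varepsilon\qquad(a\in\mathcal T_{r-i}). \tag{5}$$
For $i=0$ take $\Omega_0=U^0$ and use Lemma 2.

Given $\Omega_i$, construct $p$ and $\mathcal A$ with $R=R_i$, and put $\Omega_{i+1}=(1-\vartheta)\Omega_i+\vartheta\mathcal A$. Let $a\in\mathcal T_{r-i-1}$ and $a'=(I-p)a$. By (1) and Lemma 3(a),
$$\Lambda(\Omega_ia)=\Lambda(\Omega_i(pa))+O(r\varepsilon).$$
By Lemma 4 and (4),
$$\Lambda(\mathcal Aa)=\Lambda(\Omega_i\mathcal Aa')+O(r^2\varepsilon).$$
Both $pa$ and $\mathcal Aa'$ belong to $\mathcal T_{r-i}$. Thus (5) and Lemma 2 give
$$|\Lambda(\Omega_{i+1}a)|\le C'r\gamma^i\big((1-\vartheta)[pa]+2M\vartheta[a']\big)+C''ir^2\varepsilon+Cr^2\varepsilon,$$
where $C$ does not depend on $C''$. Since $p_s^2+(I-p_s)^2\le I$, we have $[pa]^2+[a']^2\le[a]^2$. By Cauchy–Schwarz, the expression in parentheses is at most $\gamma[a]$. Taking $C''\ge C$ proves the claim.

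Apply (5) with $i=r$ to the constant sequence $a_s=I$. Then $[a]\le M$, and by Lemma 1,
$$N\Lambda(U^ja)=\nu(F-V_{2n_{j+1}}F)=\nu(F)+O(r(j+1)).$$
Since $\varepsilon\le\gamma^r$, we obtain
$$|\nu(F)|\le Cr^3\gamma^rN+CrR_r .$$

For large $r$, the definitions give $R_{i+1}\le2^{2^{2^{R_i}}}$, so $\log^*R_r\le3r+\log^*r\le4r-2$. Choose $r=\lfloor\frac14\log^*N\rfloor$. Then $R_r\le\log_2N$. As $\log(1/\gamma)\ge1/(10M^2)$, we conclude that
$$\|F(T)\|\le Ce^{-\log^*n/(50M^2)}\log n \tag{6}$$
for large $n$. Lemma 1 covers the remaining $n$. ∎

## 4. The upper bound in terms of the dimension

Let $T$ be an $M$-polynomially bounded matrix of size at most $n$. By Paulsen's theorem, we must prove (6) for matrix polynomials $F$ of *arbitrary* degree with $\|F\|_\infty\le1$.

Replacing $T$ by $\rho T$ and letting $\rho\uparrow1$, we may assume that the eigenvalues lie in the open disc. Then $\|f(T)\|\le M\|f\|_\infty$ for all $f\in H^\infty$.

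Let $\delta=\log\frac{1+\varrho}{1-\varrho}$ be the hyperbolic metric, where $\varrho(z,w)=|z-w|/|1-\bar wz|$. Put $L=2\log(4n)$. Suppose two Blaschke products of degree at most $n$ have zero sets at distance at least $L$. Every point is at distance at least $L/2$ from one of the two sets, and there the corresponding product has modulus at least $(1-\frac1{2n})^n\ge\frac12$. So the corona theorem applies to any such pair. Below, eigenvalues are counted with algebraic multiplicity.

*Step 1: removing annuli.* For $i=0,2$, let $B_i$ be the Blaschke product over the eigenvalues $z$ with $\lfloor\delta(0,z)/L\rfloor\equiv i\pmod4$. The corona theorem gives
$$F(T)=\sum_iF(T)\,(I\otimes(B_ig_i)(T)),\qquad\|(B_ig_i)(T)\|\le C.$$
The range of $B_i(T)$ lies in the spectral subspace of the other eigenvalues. So it suffices to treat the restrictions of $T$ to these two subspaces. We may therefore assume that the eigenvalues miss every fourth annulus.

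*Step 2: splitting into clusters.* Join two eigenvalues if their distance is less than $L$, and call the connected components clusters. By the corona theorem, the Riesz projection of any union of clusters has norm at most $C$. So the Riesz projections $E_j$ of the clusters satisfy $\|\sum\pm E_j\|\le C$ for all signs. These sums are involutions, and averaging over signs gives
$$C^{-1}\|x\|^2\le\sum_j\|E_jx\|^2\le C\|x\|^2 .$$
We may therefore assume that there is a single cluster.

*Step 3: a cluster has diameter $O(L)$.* The cluster lies in an annulus $t\le\delta(0,z)\le t+3L$, on which $e^{-t-3L}\le1-|z|^2\le4e^{-t}$. We use the identity
$$\sinh^2\frac{\delta(z,w)}2=\frac{|z-w|^2}{(1-|z|^2)(1-|w|^2)}.$$
Joined eigenvalues satisfy $|z-w|\le4e^{-t+L/2}$. Hence any two eigenvalues satisfy $\sinh(\delta(z,w)/2)\le4ne^{7L/2}$.

Let $\varphi$ be a disc automorphism sending one eigenvalue to $0$. Replace $T$ by $\varphi(T)$, which is again $M$-polynomially bounded, and $F$ by $F\circ\varphi^{-1}$. The spectral radius $\rho$ is now at most $1-n^{-C}$.

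*Step 4: truncation.* Choose an integer $m\le n^C$ with $\rho^m\le1/(4Mn)$, and put $D=mn$. List the eigenvalues as $\lambda_1,\dots,\lambda_n$, adding zeros if necessary. The polynomial $\prod_i(z^m-\lambda_i^m)$ annihilates $T$. On the circle it differs from $z^D$ by at most $(1+\rho^m)^n-1\le1/(2M)$. Hence $\|T^D\|\le1/2$.

Write $F=V_DF+\sum_{j\ge0}(V_{2^{j+1}D}-V_{2^jD})F$. Factor $z^{jD}$ out of the $j$th term and apply Lemma 1. This shows that its value at $T$ has norm at most $C2^{-j}$. Finally apply (6) to $V_DF/3$, whose degree is at most $2D$, where $n\le2D\le n^C$. This proves the upper bound in Theorem A. ∎

## 5. The examples

The notation of Sections 3 and 4 is now released. Constants without a subscript $M$ are absolute.

**Proposition 5.** *Let $M>1$, let $N\ge2$ be a power of two, and put $r=\log^*N$. There are an operator $T$ and an analytic $d\times d$ polynomial $F$ of degree at most $D$ with*
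$$\|F\|_\infty\le1,\qquad\log(2dD)\le C_0^rN,\qquad\|F(T)\|\ge c_M^rN,$$
*where $0<c_M\le1\le C_0$. We can require either*

(i) *that $T$ be $M$-polynomially bounded, or*

(ii) *that $T$ be $M$-power bounded and $d=1$.*

We treat the two cases together. Write $\tau$ for the normalized trace. For matrices, matrix functions and random matrices, $\|A\|_2^2$ is the mean of $\tau(A^*A)$.

### 5.1. A tree of embeddings

**Lemma 6.** *Let $d=md'e\ge2$, with $m,d',e$ positive integers, and let $K=d^4$. There are $*$-homomorphisms $\pi_1,\dots,\pi_K:M_{d'}\to M_d$ with $\tau\circ\pi_k=\tau/m$ such that every linear functional $\varphi$ on $M_d$ satisfies*
$$\frac1K\sum_k\|m\,\varphi\circ\pi_k-\varphi(I)\tau\|^2\le\frac{3d'^3}e\|\varphi\|^2 .$$
*Functionals carry the norm dual to the operator norm.*

*Proof.* Let $\pi(A)=e_{11}\otimes A\otimes I\in M_m\otimes M_{d'}\otimes M_e$. Put $\pi_k=U_k^*\pi(\cdot)U_k$, with independent Haar unitaries $U_k$.

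For a matrix unit $e_{ab}\in M_{d'}$, the matrices $B_k=m\pi_k(e_{ab})-\tau(e_{ab})I$ are traceless and satisfy $\|B_k\|_2^2\le m$. Consider the operator $S_{ab}=K^{-1}\sum_k\langle\cdot,B_k\rangle B_k$ on the traceless part of $L^2(\tau)$. By Schur's lemma $\|\mathbb ES_{ab}\|\le m/(d^2-1)$. By independence $\mathbb E\|S_{ab}-\mathbb ES_{ab}\|_{HS}\le mK^{-1/2}$. So for some choice of the unitaries, $\sum_{a,b}\|S_{ab}\|\le3md'^2/d^2$.

The norm of $\varphi$ on $L^2(\tau)$ is at most $\sqrt d\,\|\varphi\|$. A functional $\chi$ on $M_{d'}$ satisfies $\|\chi\|^2\le d'^2\sum_{a,b}|\chi(e_{ab})|^2$. Hence the average in the lemma is at most $3md'^4\|\varphi\|^2/d$, as required. ∎

Put $\ell_r=1$ and $\ell_{j-1}=\min(N,2^{\ell_j})$, so that $\ell_0=N$. Set $m_j=\ell_{j-1}/\ell_j$ and $N_j=N/\ell_j$. Take the rooted tree of depth $r$ in which every vertex of level $j-1$ has $m_j$ children. It has $N_j$ vertices of level $j$, each with $\ell_j$ leaves in its subtree.

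Number the vertices $0,1,\dots,\mathsf t$ in depth-first preorder. The subtree of $v$ is then an interval $[v,b(v)]$. Write $|v|$ for the level of $v$, and $v_j$ for its ancestor of level $j\le|v|$.

Put $d_r=2$. For $j=r,\dots,1$, choose $*$-homomorphisms $\pi_{j,k}:M_{d_j}\to M_{d_{j-1}}$, $1\le k\le K_j$, as follows.

* In case (i), use Lemma 6 with $m=m_j$, $d'=d_j$ and $e=15d_j^3\ell_{j-1}^4$.
* In case (ii), take $K_j=m_j$, $d_{j-1}=m_jd_j$ and $\pi_{j,k}(A)=e_{kk}\otimes A$.

Put $d=d_0$. In case (i) we have $\log_2d_{j-1}\le4\log_2d_j+9\ell_j$, so $\log_2d_{j-1}\le13^{r-j+1}\ell_j$ by induction. Thus in both cases
$$\tau\circ\pi_{j,k}=\frac\tau{m_j},\qquad\frac1{K_j}\sum_k\pi_{j,k}(I)\le\frac2{m_j}I,\qquad\log K_j\le C^r\ell_j,\qquad\log d\le C^rN. \tag{7}$$

Divide the circle into $K_j$ equal arcs, and let $\pi_j^t=\pi_{j,k}$ when $t$ lies in the $k$th arc. Fix a large absolute integer $\lambda$, and put
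$$\lambda_j=\lambda r^2K_j,\qquad n_1=1,\qquad n_{v+1}=\lambda_{|v|}^2n_v\quad(1\le v\le\mathsf t),\qquad D=n_{\mathsf t+1}.$$
Then $\log D=2\sum_jN_j\log\lambda_j\le C^rN$. This is the size bound in Proposition 5. For a leaf $v$ put $k_v=\lambda_rn_v$.

Given phases $\alpha_u$, to be fixed shortly, define for $|v|=i$
$$\pi_v^{t_1,\dots,t_i}=\pi_1^{\,n_{v_1}t_1+\alpha_{v_1}}\circ\dots\circ\pi_i^{\,n_{v_i}t_i+\alpha_{v_i}}:M_{d_i}\to M_d .$$

### 5.2. The polynomial

In this subsection $v$ and $w$ denote leaves. Let $X=\operatorname{diag}(1,-1)$, and put
$$S_v(\theta)=\pi_v^{\theta,\dots,\theta}(X),\qquad s_v=\phi_{k_v/10}*S_v .$$
The matrix $S_v$ is self-adjoint, and $S_v^2$ is a projection of trace $1/N$. Also $s_v^2\le\phi_{k_v/10}*S_v^2$.

Choose the phases independently and uniformly. Suppose the last common ancestor of $v$ and $w$ has level $j$. Averaging over $\alpha_{w_r},\dots,\alpha_{w_{j+1}}$ and using (7) gives
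$$\mathbb E_\alpha\,\tau\big(S_v(\theta)^2S_w(\theta')^2\big)\le\frac{2^r}{N\ell_j}\qquad\text{for all }\theta,\theta'.$$
For fixed $v$ and $j$ there are at most $\ell_j$ such leaves $w$. We can therefore fix the phases so that
$$\Big\|\sum_vs_v^2\Big\|_2^2\le(r+1)2^r\le4^r .$$

Let $\eta=2^{-r}/100$. In the spirit of Fournier's construction [5], define recursively
$$F_{<v}=\sum_{w<v}D_w,\qquad D_v=\eta z^{k_v}(I-F_{<v}F_{<v}^*)\,s_v\,(I-F_{<v}^*F_{<v}),\qquad F=\sum_vD_v .$$
Consecutive $k_v$ have ratio at least $\lambda^2$. So, by induction, $D_v$ has spectrum in $[0.8k_v,1.2k_v]$ and $F_{<v}$ has spectrum in $[0,k_v/100]$. Thus $F$ is analytic of degree at most $D$.

We also have $\|F_{<v}\|_\infty\le 1$ and $\|F\|_\infty\le1$. Indeed, let $A,s$ be contractions and $x,y$ unit vectors. Put $a=\langle|A|x,x\rangle$ and $b=\langle|A^*|y,y\rangle$. Since $(1-t^2)^2\le2(1-t)$ on $[0,1]$,
$$|\langle(A+\eta(I-AA^*)s(I-A^*A))x,y\rangle|\le\sqrt{ab}+2\eta\sqrt{(1-a)(1-b)}\le1 .$$

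Next, $\|D_v\|_2\le\eta/\sqrt N$, so $\|F\|_2\le\eta$. Disjointness of spectra gives $\|s_vF_{<v}\|_2\le\|s_vF\|_2$ and $\|F_{<v}s_v\|_2\le\|Fs_v\|_2$. Hence
$$\sum_v\|D_v-\eta z^{k_v}s_v\|_2^2\le2\eta^2\sum_v\big(\|s_vF\|_2^2+\|Fs_v\|_2^2\big)\le4\eta^2\|F\|_2\Big\|\sum_vs_v^2\Big\|_2\le\frac{\eta^2}{25}. \tag{8}$$

### 5.3. The martingale

Put $y_t=1/n_{t+1}$ for $0\le t\le\mathsf t$. Let $\theta_0$ be uniform on $[0,2\pi]$, and let the increments $\theta_t-\theta_{t-1}$ have densities $\mathcal P_{y_{t-1}-y_t}$, all these variables being independent. Let $\mathbb E_t$ denote conditional expectation given $\mathcal F_t=\sigma(\theta_0,\dots,\theta_t)$.

For an analytic polynomial $g$ with scalar, vector or matrix values, put
$$g_t=g(e^{-y_t+i\theta_t}),\qquad g_{-1}=0,\qquad\Delta_vg=g_{b(v)}-g_{v-1}.$$
Checking monomials shows that $(g_t)_{t\ge0}$ is a martingale. Given $\mathcal F_{v-1}$, the angle $n_v\theta_v$ has a Poisson kernel of radius at most $e^{-1/2}$ as its density. Thus
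$$\text{given }\mathcal F_{v-1},\text{ the law of }n_v\theta_v \bmod 2\pi\text{ is at most 5 times the uniform law.} \tag{9}$$

Define $\mathcal F_v$-measurable objects by
$$\pi_v=\pi_v^{\theta_{v_1},\dots,\theta_{v}},\qquad W_v=N_{|v|}\pi_v(I),\qquad\psi_v=Ne^{-ik_v\theta_v}\pi_v(X)\quad(v\text{ a leaf}).$$
At the root, $\pi_0$ is the identity map and $W_0=I$.

**Lemma 7.** *If $\lambda$ is large enough, then $\big|\sum_{|v|=r}\mathbb E\,\tau(\psi_v\Delta_vF)\big|\ge\eta N/2$.*

*Proof.* Sums here run over leaves. We have $k_wy_{w-1}\ge\lambda$ and $k_wy_w\le1/\lambda$. By Parseval's identity, each of the three quantities
$$\|(D_w)_{w-1}\|_2^2,\qquad\|D_w\|_2^2-\|(D_w)_w\|_2^2,\qquad\|(D_w)_w-D_w(e^{i\theta_w})\|_2^2$$
is at most $C\|D_w\|_2^2/\lambda$. The first two control $\sum_{v\ne w}\|\Delta_vD_w\|_2^2$, by orthogonality of martingale differences. For fixed $v$, the $\Delta_vD_w$ are orthogonal, since their spectra in $\theta_0$ are disjoint. Hence
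$$\sum_v\|\Delta_vF-D_v(e^{i\theta_v})\|_2^2\le C\eta^2/\lambda. \tag{10}$$

Next let $t$ be an independent variable with density $\phi_{k_v/10}$. We compare $S_v(\theta_v-t)$ with $\pi_v(X)$. For $u=v_j$ with $1\le j\le r$, the displacement $x=\theta_v-t-\theta_u$ is independent of the uniform angle $\theta_u$. It satisfies $\mathbb P(n_u|x|>h)\le C/(\lambda_jh)$. So the two matrices use different arcs at level $j$ with probability at most $K_jh+C/(\lambda_jh)$.

Take $h=(K_j\lambda_j)^{-1/2}$ and sum over $j$. The two matrices then agree except with probability at most $C\lambda^{-1/2}$. Both always have $L^2(\tau)$ norm $N^{-1/2}$. By Jensen's inequality,
$$\|s_v(\theta_v)-\pi_v(X)\|_2^2\le C\lambda^{-1/2}/N .$$
Together with (8) and (10), this gives, for large $\lambda$,
$$\sum_v\|\Delta_vF-\eta e^{ik_v\theta_v}\pi_v(X)\|_2^2\le\eta^2/4 .$$
Finally, $\tau(\psi_ve^{ik_v\theta_v}\pi_v(X))=1$ and $\|\psi_v\|_2=\sqrt N$. Apply Cauchy–Schwarz. ∎

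### 5.4. Two estimates for scalar multipliers

From now on $g$ is a column-valued polynomial and $h$ is a row-valued polynomial. For a column $x$ and a row $y$, put $|x|_v=|W_v^{1/2}x|$ and $|y|_v=|yW_v^{1/2}|$. Note that $|y\psi_vx|\le|y|_v|x|_v$. Define
$$Q_i(g)^2=\sum_{|v|=i}\mathbb E|\Delta_vg|_v^2,\qquad Q(g)=\sum_{i=0}^rQ_i(g),$$
and likewise for $h$.

**Lemma 8.** *In case (i), let $f$ be a scalar polynomial with $\|f\|_\infty\le1$. In case (ii), let $f=z^p$ with $p\ge1$. Then*
$$\Big(\sum_{|v|=i}\mathbb E|\Delta_vf|^2|g_{v-1}|_v^2\Big)^{1/2}\le\sum_{j<i}C_1^{\,i-j}Q_j(g), \tag{11}$$
*and the same holds for $h$. Moreover,*
$$\sum_{|v|=r}\mathbb E\,|\Delta_vf|\,|h_{v-1}\psi_vg_{v-1}|\le C_1^rQ(g)Q(h). \tag{12}$$

*Proof.* For a child $w$ of $u$, put $g^w=g_{w-1}-g_{u-1}$. Let $\Gamma_u(g)=\max_w|g^w|_u$, the maximum being over the children of $u$. Since $W_u^{1/2}g^w=\mathbb E_{w-1}(W_u^{1/2}\Delta_ug)$, Doob's inequality and telescoping give
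$$\sum_{|u|=j}\mathbb E\,\Gamma_u(g)^2\le4Q_j(g)^2,\qquad g_{v-1}=\sum_{j<|v|}g^{v_{j+1}}. \tag{13}$$
Everything said about $g$ applies also to $h$.

**Case (i).** Let $w$ be a child of $u$, with $|u|=j$. Let $x$ be a column and $y$ a row, both $\mathcal F_{w-1}$-measurable. Let $\mathcal E_w(y,x)$ be the largest of the numbers $|y(W_v-W_u)x|$ and $|y\psi_vx|$, where $v$ ranges over the vertices, respectively the leaves, of the subtree of $w$. We claim that
$$\big(\mathbb E_{w-1}\,\mathcal E_w(y,x)^2\big)^{1/2}\le\ell_j^{-1}|y|_u|x|_u. \tag{14}$$

To see this, put $\varphi(A)=N_j\,y\,\pi_u(A)x$. Then $\|\varphi\|\le|y|_u|x|_u$ and $\varphi(I)=yW_ux$. Let $k$ be the index of the arc containing $n_w\theta_w+\alpha_w$. Each of $yW_vx$ and $y\psi_vx$ has the form $m_{j+1}\varphi(\pi_{j+1,k}(A))$ with $\|A\|\le\ell_j$. Here $\tau(A)=1$ in the first case and $\tau(A)=0$ in the second. Hence
$$\mathcal E_w(y,x)\le\ell_j\,\|m_{j+1}\varphi\circ\pi_{j+1,k}-\varphi(I)\tau\|,$$
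and (14) follows from Lemma 6 and (9).

For $v$ in the subtree of $w$ we have $|g^w|_v^2\le\Gamma_u(g)^2+\mathcal E_w((g^w)^*,g^w)$. The vertex $u$ has at most $\ell_j$ children, so (14) gives $\mathbb E\max_{w,v}|g^w|_v^2\le2\,\mathbb E\,\Gamma_u(g)^2$. With (13), this yields the maximal inequality
$$\Big(\mathbb E\max_{|v|=i}|g_{v-1}|_v^2\Big)^{1/2}\le3\sum_{j<i}Q_j(g). \tag{15}$$

Next, for nonnegative $\mathcal F_v$-measurable variables $Y_v$,
$$\sum_{|v|=i}\mathbb E|\Delta_vf|^2Y_v\le5\,\mathbb E\max_{|v|=i}Y_v. \tag{16}$$
Indeed, replace $Y_v$ by its running maximum along level $i$ and sum by parts. Then use
$$\mathbb E_{b(v)}\sum_{v'\ge v,\ |v'|=i}|\Delta_{v'}f|^2\le4+1,$$
which holds by orthogonality of martingale increments. Now (15) and (16) give (11).

For (12), telescope along the ancestors of a leaf $v$. With $u=v_j$ and $w=v_{j+1}$,
$$h_{v-1}\psi_vg_{v-1}=\sum_{j=0}^{r-1}\big(h^w\psi_vg^w+h^w\psi_vg_{u-1}+h_{u-1}\psi_vg^w\big).$$
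Fix $j$, and recall that each $u$ of level $j$ has $\ell_j$ leaves in its subtree. By (14), (13) and $|\Delta_vf|\le2$, the first term contributes at most
$$2\sum_{|u|=j}\mathbb E\,\Gamma_u(h)\Gamma_u(g)\le8Q_j(h)Q_j(g).$$
For the second term, use conditional Cauchy–Schwarz and (14), and then Cauchy–Schwarz again. Its contribution is at most
$$\Big(\sum_{|v|=r}\mathbb E|\Delta_vf|^2|g_{v_j-1}|_{v_j}^2\Big)^{1/2}\Big(\sum_{|v|=r}\ell_j^{-2}\,\mathbb E\,\Gamma_{v_j}(h)^2\Big)^{1/2}\le14\,Q(g)Q_j(h),$$
by (16), (15) and (13). The third term is symmetric. Summing over $j$ proves (12).

**Case (ii).** Let $u$ be the parent of $v$, and let $|v|=i$. By (9), $\mathbb E_{v-1}W_v\le5W_u$. Iterating this in (13) gives
$$(\mathbb E|g_{v-1}|_u^2)^{1/2}+(\mathbb E|g_{v-1}|_v^2)^{1/2}\le\sum_{j<i}C^{i-j}Q_j(g). \tag{17}$$
We claim that
$$\mathbb E_{v-1}\big(|\Delta_vf|^2W_v\big)\le C\kappa_vW_u,\qquad\text{where }\kappa_v=\min(py_{v-1},\,e^{-py_{b(v)}}). \tag{18}$$
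The bound by $e^{-py_{b(v)}}$ follows from $|\Delta_vf|\le2e^{-py_{b(v)}}$.

For the other bound, put $\xi=\theta_v-\theta_{v-1}$ and $\xi'=\theta_{b(v)}-\theta_v$. Then
$$|\Delta_vf|\le\Phi:=\min\big(2,\ p(y_{v-1}+|\xi|+|\xi'|)\big).$$
Given $\mathcal F_{v-1}$, the positive matrix $W_v$ is a function of $\xi$ with period $2\pi y_{v-1}$ and mean $W_u$ over a period. For fixed $\xi'$, the product of $\Phi^2$ with the density of $\xi$ varies by a bounded factor on each period. So the left side of (18) is at most $C(\mathbb E\Phi^2)W_u$. The Cauchy tail bound gives $\mathbb E\Phi^2\le Cpy_{v-1}$, which proves (18).

The intervals $[y_{b(v)},y_{v-1}]$ with $|v|=i$ do not overlap, and the endpoints of each have ratio at least $2$. Splitting them according to their position relative to $1/p$ gives $\sum_{|v|=i}\kappa_v^{1/2}\le C$. Now (11) follows from (17) and (18). By Cauchy–Schwarz, the $v$th term in (12) is at most $C^r\kappa_v^{1/2}Q(g)Q(h)$. So (12) follows too. ∎

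### 5.5. The operator

Choose $0<\epsilon<\min(1/2,1/C_1)$ so that $M_1+\epsilon\le M$, where $M_1=(1-C_1\epsilon)^{-1}$. On column polynomials, and likewise on row polynomials, put
$$\|g\|_0^2=\sum_{i=0}^r\epsilon^{2i}Q_i(g)^2 .$$
Then $Q(g)\le2\epsilon^{-r}\|g\|_0$.

Let $f$ be as in Lemma 8. Since $\Delta_v(fg)=f_{b(v)}\Delta_vg+(\Delta_vf)g_{v-1}$, estimate (11) gives $Q_i(fg)\le\sum_{j\le i}C_1^{i-j}Q_j(g)$. By Young's inequality for sequences,
$$\|fg\|_0\le M_1\|g\|_0,\qquad\|fh\|_0\le M_1\|h\|_0. \tag{19}$$

Define the bilinear form
$$\beta(g,h)=\sum_{|v|=r}\mathbb E\,h_{v-1}\psi_v\Delta_vg .$$
For each $g$, the functional $\beta(g,\cdot)$ is bounded for $\|\cdot\|_0$, because $\mathbb E|h_{v-1}|^2\le Q_0(h)^2$. A direct computation gives
$$\beta(fg,h)-\beta(g,fh)=\sum_{|v|=r}\mathbb E\,(\Delta_vf)\,h_{v-1}\psi_v(\Delta_vg+g_{v-1}).$$
By (11) for $h$, and by (12), this has modulus at most $2C_1^rQ(g)Q(h)$. Put $\mu=\epsilon^{2r+1}/(8C_1^r)$. With (19) we obtain
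$$\mu\|\beta(fg,\cdot)\|\le M_1\mu\|\beta(g,\cdot)\|+\epsilon\|g\|_0. \tag{20}$$

Let $\mathcal H$ be the completion of the column polynomials in the Hilbert norm
$$\|g\|^2=\|g\|_0^2+\mu^2\|\beta(g,\cdot)\|^2,$$
and let $T$ be multiplication by $z$ on $\mathcal H$. By (19) and (20), $\|f(T)\|\le M_1+\epsilon\le M$. So $T$ is $M$-polynomially bounded in case (i) and $M$-power bounded in case (ii).

The constant columns $e_1,\dots,e_d$ are unit vectors of $\mathcal H$, and the constant rows satisfy $\|e_a^{\top}\|_0=1$. The transpose $F^{\top}$ has supremum norm at most $1$, and $F^{\top}(T)$ maps $(e_a)_{a\le d}$ to $(Fe_a)_{a\le d}$. By Lemma 7,
$$\|F^{\top}(T)\|\ge\mu\Big|\frac1d\sum_a\beta(Fe_a,e_a^{\top})\Big|=\mu\Big|\sum_{|v|=r}\mathbb E\,\tau(\psi_v\Delta_vF)\Big|\ge\frac{\mu\eta N}2\ge c_M^rN .$$
In case (ii) all the matrices $S_v$ are diagonal, hence so is $F$. One of its scalar entries therefore satisfies the same lower bound. This proves Proposition 5. ∎

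## 6. The lower bounds in Theorems A and B

Put $t=\log^*n$. If $C_0^{-t}\log n<2$, the lower bounds follow from $\sigma_M(n),\Pi_M(n)\ge1$. Otherwise, let $N$ be the largest power of two not exceeding $C_0^{-t}\log n$. Then $\log^*N\le t$, so Proposition 5 gives
$$2dD\le n,\qquad\|F(T)\|\ge\tfrac12(c_M/C_0)^t\log n .$$
Case (ii) completes the proof of Theorem B.

For Theorem A, take $T$ and $F$ from case (i). Let $J$ be the truncated shift $e_k\mapsto e_{k+1}$ on the space with orthonormal basis $e_0,\dots,e_{2D-1}$. For a scalar polynomial $f$, the operator $f(T\otimes J)$ is a compression of multiplication by $f(\zeta T)$ on $L^2(\mathbb T;\mathcal H)$. So $T\otimes J$ is $M$-polynomially bounded.

Put $u=\sum_{k<2D}e_k$ and $u'=\sum_{D\le k<2D}e_k$. Then $\langle J^ku,u'\rangle=D$ for $0\le k\le D$, and $\|u\|\|u'\|=\sqrt2D$. Hence, for $x,y\in\mathcal H^d$,
$$\langle F(T\otimes J)(x\otimes u),\,y\otimes u'\rangle=D\langle F(T)x,y\rangle .$$
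Choose a unit vector $x=(x_a)_{a\le d}$ with $\|F(T)x\|\ge\|F(T)\|/\sqrt2$. Let $T_0$ be the restriction of $T\otimes J$ to the invariant subspace generated by the vectors $x_a\otimes u$. Since $J^{2D}=0$, this subspace has dimension at most $2dD\le n$.

The matrix $T_0$ is nilpotent and $M$-polynomially bounded, and $\|F(T_0)\|\ge\|F(T)\|/2$. Add a zero block to reach size $n$, and apply Paulsen's theorem. This completes the proof of Theorem A. ∎

## References

1. A. B. Aleksandrov and V. V. Peller, Hankel operators and similarity to a contraction, *Internat. Math. Res. Notices* (1996), 263–275.
2. J. Bourgain, On the similarity problem for polynomially bounded operators on Hilbert space, *Israel J. Math.* 54 (1986), 227–241.
3. W. S. Cohn and I. E. Verbitsky, Factorization of tent spaces and Hankel operators, *J. Funct. Anal.* 175 (2000), 308–329.
4. K. R. Davidson and V. I. Paulsen, Polynomially bounded operators, *J. Reine Angew. Math.* 487 (1997), 153–170.
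5. J. J. F. Fournier, An interpolation problem for coefficients of $H^\infty$ functions, *Proc. Amer. Math. Soc.* 42 (1974), 402–408.
6. J. B. Garnett, *Bounded Analytic Functions*, Springer, 2007, Chapter VIII.
7. L. B. Page, Bounded and compact vectorial Hankel operators, *Trans. Amer. Math. Soc.* 150 (1970), 529–539.
8. V. I. Paulsen, Every completely polynomially bounded operator is similar to a contraction, *J. Funct. Anal.* 55 (1984), 1–17. For the statement with the exact constant, see [10, Theorem 0.1].
9. V. V. Peller, Estimates of functions of power bounded operators on Hilbert spaces, *J. Operator Theory* 7 (1982), 341–372.
10. G. Pisier, A polynomially bounded operator on Hilbert space which is not similar to a contraction, *J. Amer. Math. Soc.* 10 (1997), 351–369.
11. E. Rydhe, On the characterization of Triebel–Lizorkin type spaces of analytic functions, arXiv preprint, September 2016.
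12. E. Rydhe, Vectorial Hankel operators, Carleson embeddings, and notions of BMOA, arXiv:1604.05505.
13. F. L. Schwenninger, Functional calculus estimates for Tadmor–Ritt operators, arXiv:1507.00049.
14. P. Vitse, Functional calculus under the Tadmor–Ritt condition, and free interpolation by polynomials of a given degree, *J. Funct. Anal.* 210 (2004), 43–72.
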